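# The almost reducibility conjecture for several frequencies and in every rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an analytic quasi-periodic $GL(m,\mathbb C)$-cocycle over a translation of $\mathbb T^d$ is almost reducible if and only if its Lyapunov exponents do not change under imaginary shifts of the phase. There is no smallness assumption. The theorem holds for every $m$. It covers every irrational frequency when $d=1$, and every Diophantine frequency, as well as a residual set of frequencies, when $d\ge2$. The conjugacies satisfy quantitative estimates on every smaller strip and can be chosen in the classical real groups. As an application, multi-frequency Schrödinger operators with Diophantine frequency have purely absolutely continuous spectral measures on the subcritical set, for every phase.

## 1. Introduction

Write $e(t)=e^{2\pi it}$, $e_k(z)=e(k\cdot z)$ and $\|t\|_{\mathbb T}=\operatorname{dist}(t,\mathbb Z)$. We use the $\ell^1$ norm for Fourier indices and the sup norm on $\mathbb R^d$ and $\mathbb T^d=\mathbb R^d/\mathbb Z^d$. Put
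$$\mathbb T^d_h=\{x+iy:x\in\mathbb T^d,\ |y|<h\},\qquad \|f\|_r=\sup_{|y|\le r}\|f(x+iy)\|.$$
The symbol $\|B^{\pm1}\|$ means $\max(\|B\|,\|B^{-1}\|)$.

Let $\alpha\in\mathbb R^d$ and let $A:\mathbb T^d_h\to GL(m,\mathbb C)$ be holomorphic. The iterates are $A_n(z)=A(z+(n-1)\alpha)\cdots A(z)$ and $A_{-n}(z)=A_n(z-n\alpha)^{-1}$. The Lyapunov exponents $L_1(y)\ge\dots\ge L_m(y)$ are defined by
$$\lambda_j(y):=L_1(y)+\dots+L_j(y)=\inf_{n\ge1}\frac1n\int_{\mathbb T^d}\log\|\wedge^jA_n(x+iy)\|\,dx .$$
The cocycle is *almost reducible on the strip $r$* if there are invertible holomorphic $B_n$ and a constant $D\in GL(m,\mathbb C)$ with $\|B_n(\cdot+\alpha)^{-1}AB_n-D\|_r\to0$.

### Previous results

For Diophantine $\alpha$, cocycles close enough to a constant are almost reducible. This is due to Eliasson [E1, E2], to Krikorian [K] for compact groups, and to Chavaudret [C1, C2] for the classical groups, in Gevrey classes and on a fixed strip. Hou and You [HY] removed the arithmetic condition for one frequency and $SL(2,\mathbb R)$.

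The global problem is to say exactly which cocycles are almost reducible. For $d=1$ and $SL(2,\mathbb R)$, the answer is Avila's Almost Reducibility Conjecture [A1], which he proved in [A2, A3]: they are those for which $L_1(y)$ is constant near $y=0$. Ge [G] gave another approach for Schrödinger cocycles.

Still for $d=1$, renormalization gives analogues in compact groups. See Hou–Pan–Zhou [HPZ] for $SO(3)$ and Ge–Jitomirskaya–You [GJY] for unitary center cocycles. Avila–Jitomirskaya–Sadel [AJS] proved that, for $d=1$, constancy of the exponents makes the Oseledets splitting dominated.

We know of no such characterization for general cocycles of higher rank. We know of none for $d\ge2$, even in $SL(2,\mathbb R)$. See [FK, §5] for a survey.

### Results

Fix $\tau\ge1$. An integer $Q$ is a *good scale* for $\alpha$ if

* **(G1)** every point of $\mathbb T^d$ is at distance $<Q^{-1/\tau}$ from some $l\alpha$ with $0\le l\le Q$;
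* **(G2)** $\|k\cdot\alpha\|_{\mathbb T}>Q^{-\tau}$ for all $k\in\mathbb Z^d$ with $0<|k|<Q$.

We call $\alpha$ *admissible* if, for some $\tau$, it has infinitely many good scales. The translation by $\alpha$ is then uniquely ergodic. The class is large:

* If $d=1$, **every irrational** is admissible. With $\tau=2$, all large continued fraction denominators are good.
* Suppose $\alpha$ is **Diophantine**, that is, $\|k\cdot\alpha\|_{\mathbb T}\ge\gamma|k|^{-s}$ for some $\gamma,s>0$ and all $k\neq 0$. By the Erdős–Turán–Koksma inequality, all large $Q$ are good for some $\tau=\tau(d,s)$.
* (G1) and (G2) are open conditions on $\alpha$. So the admissible vectors also form a **residual** set.

**Theorem A.** *Let $\alpha$ be admissible and let $A:\mathbb T^d_h\to GL(m,\mathbb C)$ be holomorphic. The following are equivalent.*

1. *The exponents $L_1(y),\dots,L_m(y)$ are constant on $|y|<h$.*
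2. *The cocycle is almost reducible on every strip $r<h$.*
3. *For every $0<r<h$ and $p\ge1$ there are $c,C>0$ such that, for every large good scale $Q$, one can write $B(z+\alpha)^{-1}A(z)B(z)=D+F(z)$ with $B$ holomorphic, $D$ constant, and*
$$\|F\|_r\,\|B^{\pm1}\|_r^{\,p}\le e^{-cQ},\qquad \|B^{\pm1}\|_r\le e^{Q},\qquad \|B^{\pm1}\|_0\le e^{o(Q)},\qquad \|D^{\pm1}\|\le C .$$

**Theorem B.** *Suppose that (1) holds and $A(\mathbb T^d)\subset G$, where $G$ is one of $GL(m,\mathbb R)$, $SL(m,\mathbb R)$, $Sp(m,\mathbb R)$, $O(a,b)$, $U(a,b)$. Then in (3) one can take $D\in G$ and $B(\mathbb R^d)\subset G$. The map $B$ is $\mathbb Z^d$-periodic for $U(a,b)$ and $2\mathbb Z^d$-periodic for the other groups.*

Taking $p=2$ shows that $A$ is a $\|\cdot\|_r$-limit of the reducible cocycles $B(\cdot+\alpha)DB^{-1}$. In the analytic category, the smallness hypothesis of [C1, C2] is thus replaced by a necessary and sufficient condition.

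For real analytic $V:\mathbb T^d\to\mathbb R$, consider
$$(H_x\psi)_n=\psi_{n+1}+\psi_{n-1}+V(x+n\alpha)\psi_n,\qquad A^E=\begin{pmatrix}E-V&-1\\1&0\end{pmatrix}.$$
A real energy $E$ is *subcritical* if the exponents of $A^E$ vanish for all $y$ near $0$.

**Theorem C.** *Let $d\ge1$ and let $\alpha$ be Diophantine. For every $x\in\mathbb T^d$, the spectral measures of $H_x$ are absolutely continuous on the set of subcritical energies.*

For $d=1$, Theorem C is due to Avila. For $d\ge2$, the known results [E1, HWZ] are perturbative. Our proofs do not use [A2, A3], so they also give a new proof of Avila's theorem, with one argument for all irrationals. We do not know whether (1) implies (2) for the non-admissible minimal translations when $d\ge2$.

### Method

There are two steps, and neither uses a KAM iteration or renormalization.

In §3 a maximum principle in the two variables (time, exterior degree) improves subexponential growth. The normalized iterates stay below $e^{o(Q)}$ up to *any* polynomial time $Q^p$.

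In §5 we apply polynomial spectral cutoffs of the transfer operator to the constant frame. Determinants of the resulting vectors are single Fourier modes, up to exponentially small errors. One of them is essentially a nonzero constant, and its columns give the conjugacy.

Several ingredients have predecessors. Lemma 1 is an exact form of the avalanche principle of Goldstein and Schlag [GS]. The first two steps of §3 are inspired by [BJ, B]. Almost invariant vectors are used in [AJ, A2]. The removal of resonances in §5.3 follows [E2, C2]. The scheme of §6 comes from [A4].

## 2. Three lemmas

**Lemma 1.** *For square matrices $g_1,g_2,g_3$,*
$$\|g_3g_2\|\,\|g_2g_1\|\le\|g_3g_2g_1\|\,\|g_2\|+\|g_3\|\,\|g_1\|\,\|\wedge^2g_2\|.$$

*Proof.* For rows $\xi,\xi'$ and columns $u,u'$,
$$(\xi g_2u)(\xi'g_2u')-(\xi g_2u')(\xi'g_2u)=(\xi\wedge\xi')(\wedge^2g_2)(u\wedge u').$$
Choose unit vectors with $|\zeta g_3g_2u|=\|g_3g_2\|$ and $|\xi'g_2g_1w|=\|g_2g_1\|$. Take $\xi=\zeta g_3$ and $u'=g_1w$. ∎

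**Lemma 2.** *Let $v\le S$ be continuous and plurisubharmonic on $\mathbb T^d_r$. Suppose $|y|\le r_1<r$ and $\int v(x+iy)\,dx\ge0$. Then for $t\in\mathbb R^d$,*
$$\int|v(x+t+iy)-v(x+iy)|\,dx\le C(d,r-r_1)\,S\,|t|^{1/2}.$$

*Proof.* Let $\delta=r-r_1$, and let $w\ge0$ be superharmonic on the annulus $\mathbb T^1_\delta$. We claim that
$$\int_{\mathbb T}|w(x+t)-w(x)|\,dx\le C|t|^{1/2}\int_{\mathbb T}w .$$
By the Riesz representation, $w$ is a positive superposition of Green functions and Poisson kernels, so it suffices to check these. For Poisson kernels, and for poles $\zeta$ with $|\operatorname{Im}\zeta|\ge\delta/2$, use Harnack's inequality. For the other poles, the Green function has mean bounded below on $\mathbb T$. It also differs there from $-\log|e(x)-e(\zeta)|$ by a function with bounded derivative. The $k$-th Fourier coefficient of this logarithm is $O(1/|k|)$, and Parseval's identity gives the claim.

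Now apply the claim to $w=S-v$ in one coordinate at a time and integrate over the other coordinates. Finally use $\int w(x+iy)\,dx\le S$. ∎

**Lemma 3.** *For any $\alpha\in\mathbb R^d$ and $i\ge0$, put*
$$\eta_i=\max_{0\le l\le 8\cdot2^i}\ \min_{l'\in\mathbb Z}\ \max\big(\operatorname{dist}_{\mathbb T^d}(l\alpha,l'\alpha),\,2^{-i}|l'|\big).$$
*Then $\sum_i\eta_i^{1/4}\le C(d)$.*

*Proof.* Clearly $\eta_i\le1/2$. Fix $0<\eta<1/2$, and let
$$U(s)=\{l\alpha:|l|\le s\}+[-\eta/2,\eta/2]^d\subset\mathbb T^d.$$
The measure $|U(s)|$ is nondecreasing in $s$ and lies in $[\eta^d,1]$.

If $\eta_i>\eta$, then $U(\eta2^{i-1})$ is disjoint from its translate by some $l\alpha$ with $0\le l\le8\cdot2^i$. Hence $|U(9\cdot2^i)|\ge2|U(\eta2^{i-1})|$. In each residue class modulo $\lceil\log_2(18/\eta)\rceil$, this can happen for at most $d\log_2(1/\eta)$ indices $i$. So $\#\{i:\eta_i>\eta\}\le C\log^2(1/\eta)$. Sum over dyadic $\eta$. ∎

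## 3. The growth estimate

In §3 and §4 we assume condition (1) and that $\det A$ is constant. The second assumption is removed in §5.5.

For $0\le j\le m$, set
$$\Gamma_n^j=e^{-n\lambda_j}\wedge^jA_n,\qquad v_n^j=\log\|\Gamma^j_n\|,\qquad a_n^j(y)=\int v_n^j(x+iy)\,dx .$$
The functions $v_n^j$ are continuous and plurisubharmonic, and they are subadditive along orbits. We have $v^0_n=v^m_n=0$ and $a_n^j\ge0$, and $|v^j_{n+1}-v^j_n|\le C$ on each closed substrip. By Kingman's theorem, $v_n^j/n\to0$ almost everywhere on each torus $\mathbb T^d+iy$.

For $0<j<m$ we have $\|\wedge^2(\wedge^jg)\|=\|\wedge^{j-1}g\|\,\|\wedge^{j+1}g\|$ and $2\lambda_j\ge\lambda_{j-1}+\lambda_{j+1}$. Therefore
$$\log\|\wedge^2\Gamma_n^j\|\le v_n^{j-1}+v_n^{j+1}.\tag{3.1}$$
Define
$$\mathcal M(n,r)=\max_{0\le j\le m}\ \max_{0\le l\le n}\ \sup_{|y|\le r}v_l^j(x+iy).$$

**Proposition 4.** *Let $0<r'<r<h$. There is $c=c(m,\tau)>0$ such that, for every large $Q$ satisfying (G1) and every integer $n\ge Q$,*
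$$\mathcal M(Q^cn,r')\le C\big(\mathcal M(n,r)+\log Q\big).$$
*The constant $C$ and the threshold for $Q$ depend only on $d,m,\tau,r,r'$ and a bound for $\|A^{\pm1}\|_r$.*

*Proof.* We may assume $m\ge2$. Put
$$M=\mathcal M(n,r)+\log Q,\qquad\beta=M/n,\qquad\sigma=\frac1{30\tau},\qquad K=\lceil Q^{3\sigma}\rceil .$$
By subadditivity, on $|y|\le r$,
$$v_N^j\le M+\beta N,\qquad v^j_{kn}\le kM.\tag{3.2}$$
Fix $y$ with $|y|\le r_1:=(r+r')/2$, and regard all functions as functions of $x\in\mathbb T^d$. All estimates are uniform in $y$. We omit $j$ when it is fixed.

**Step 1: translation errors are summable.** Let
$$\omega(N)=\max_j\max_{0\le l\le4N}\|v^j_N(\cdot+l\alpha)-v^j_N\|_{L^1},$$
and let $N_0$ be the power of $2$ in $[nQ^\sigma,2nQ^\sigma)$. We claim that
$$\sum_{N\ge N_0}\frac{1+\omega(N)}{N^2}\le C\beta Q^{-\sigma/4}.\tag{3.3}$$

Take $2^i\ge N_0$ and $2^i\le N<2^{i+1}$, and put $R=\lfloor\eta_i2^i\rfloor$. For $0\le l\le R$, the function
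$$v_N(\cdot+l\alpha)+2M+\beta R-v_{N+R}$$
is nonnegative, by subadditivity and (3.2). Its integral does not depend on $l$. Hence
$$\|v_N(\cdot+l\alpha)-v_N\|_{L^1}\le2(a_N-a_{N+R}+2M+\beta R)\qquad(|l|\le R).$$
By the definition of $\eta_i$ and Lemma 2, the same bound holds for $0\le l\le4N$ after adding $C\beta N\eta_i^{1/2}$.

The sum of $a_N-a_{N+R}$ over $2^i\le N<2^{i+1}$ telescopes. It is at most $C\beta R2^i$, because $0\le a_N\le 2\beta N$. Thus
$$\sum_{2^i\le N<2^{i+1}}\frac{1+\omega(N)}{N^2}\le C\big(\beta\eta_i^{1/2}+M2^{-i}\big).$$
By (G1), $\eta_i\le\max(Q^{-1/\tau},Q2^{-i})\le Q^{-\sigma}$. Lemma 3 now gives (3.3).

**Step 2: a rate of convergence.** We show that, for some $c=c(m,\tau)\in(0,\sigma/4]$,
$$a^j_{Kn}\le CKMQ^{-c}.\tag{3.4}$$

For real $t\ge N_0$, write $v_t=v_{\lfloor t\rfloor}$. Define the following function of $x$, where $a,b$ run over integers:
$$\delta(t)=1+6\max_j\max_{0\le a<b\le4}\big|v^j_{\lfloor bt\rfloor-\lfloor at\rfloor}(x+\lfloor at\rfloor\alpha)-v^j_{(b-a)t}(x)\big| .$$
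Then $\|\delta(t)\|_{L^1}\le C\sum_{b=1}^4(1+\omega(\lfloor bt\rfloor))$. By (3.3),
$$\int_{N_0}^{2N_0}\sum_{i\ge0}\frac{\|\delta(2^it)\|_{L^1}}{2^it}\,\frac{dt}t=\int_{N_0}^\infty\frac{\|\delta(t)\|_{L^1}}{t^2}\,dt\le C\beta Q^{-\sigma/4}.$$
So we can fix $t_0\in[N_0,2N_0]$ such that
$$\mathcal E:=\sum_{i\ge0}\frac{\delta(2^it_0)}{2^it_0}\qquad\text{satisfies}\qquad\|\mathcal E\|_{L^1}\le C\beta Q^{-\sigma/4}.$$

Fix $0<j<m$ and a point $x$ at which $\mathcal E<\infty$ and $v_t/t\to0$. Put $w_t=v_t^{j-1}+v_t^{j+1}$ and $\Delta_t=v_{2t}-v_t$. Apply Lemma 1 and (3.1) to consecutive blocks of lengths $(t,t,t)$, and then $(2t,t,t)$, with endpoints rounded down. This gives
$$2v_{2t}\le\max(v_{3t}+v_t,\ 2v_t+w_t)+\delta(t),$$
$$v_{3t}+v_{2t}\le\max(v_{4t}+v_t,\ v_{2t}+v_t+w_t)+\delta(t).$$
Subadditivity gives $w_{2t}\le2w_t+\delta(t)$.

Suppose that $2\Delta_t-w_t>2\delta(t)$. The first inequality forces $v_{3t}\ge v_{2t}+\Delta_t-\delta(t)$. The second then forces $v_{4t}\ge v_{3t}+\Delta_t-\delta(t)$. Hence
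$$\frac{\Delta_{2t}}{2t}\ge\frac{\Delta_t}t-\frac{\delta(t)}t,\qquad\frac{2\Delta_{2t}-w_{2t}}{2t}\ge\frac{2\Delta_t-w_t}t-\frac{3\delta(t)}t .$$

Now let $s=2^it_0$. If $2\Delta_s-w_s>3s\mathcal E$, then by induction these inequalities apply to $t=s,2s,4s,\dots$. Since $\Delta_t/t\to0$, we get $\Delta_s\le s\mathcal E$. So in all cases, almost everywhere,
$$v^j_{2s}\le v^j_s+\tfrac12(v_s^{j-1})^++\tfrac12(v_s^{j+1})^++2s\mathcal E .$$

Let $\phi(s)=s^{-1}\sum_j\sin(\pi j/m)\,\|(v_s^j)^+\|_{L^1}$. Taking positive parts, integrating and summing, we obtain
$$\phi(2s)\le\frac{1+\cos(\pi/m)}2\,\phi(s)+C\beta Q^{-\sigma/4}.$$
Also $\phi(t_0)\le C\beta$. After $\lceil\sigma\log_2Q\rceil$ doublings we find an integer $N_1\le8nQ^{2\sigma}$ with $a^j_{N_1}\le C\beta N_1Q^{-c}$ for all $j$. Subadditivity gives $a_{Kn}\le(Kn/N_1)a_{N_1}+M+\beta N_1$, which proves (3.4).

**Step 3: concentration.** Write $V_k^j=v^j_{kn}$ and $b_k^j=a^j_{kn}$. From now on $\varepsilon$ denotes a nonnegative function, which may change from line to line, with $\|\varepsilon\|_{L^1}\le CMK^{-4}$. We claim that, for $0\le k\le K$,
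$$V_{k+1}\le b_k+2M+\varepsilon,\qquad V_k\ge b_{k+1}-2M-\varepsilon.\tag{3.5}$$

For $s\in\mathbb T^d$, use (G1) to choose $0\le l(s)\le Q\le n$ with $l(s)\alpha$ within $Q^{-1/\tau}$ of $s$. Subadditivity gives
$$V_{k+1}(x)\le V_k(x+l(s)\alpha)+2M,\qquad V_k(x)\ge V_{k+1}(x-l(s)\alpha)-2M.$$
Replace $l(s)\alpha$ by $s$ and average over $s$. By Lemma 2, the error has $L^1$ norm at most $CKMQ^{-1/(2\tau)}\le CMK^{-4}$. This proves (3.5).

**Step 4: the maximum principle.** Let $\xi=\max_jb^j_K/K$ and
$$\Psi_k^j=M\Big(3+100\,j(m-j)+\frac{k(2K-k)}{K^2}\Big)+k\xi .$$
We claim that $b_k^j\le\Psi_k^j$ for $0\le j\le m$ and $0\le k\le K$.

Suppose instead that $b_k^j-\Psi_k^j$ has a positive maximum at $(j,k)$. Then $0<j<m$ and $3<k<K$. Put $b=b_k^j$. The barrier $\Psi$ is increasing in $k$ and has constant second differences in each variable. So maximality gives
$$b^j_{k'}\le b,\qquad b_{k'}^{j-1}+b_{k'}^{j+1}\le2b-200M\qquad(k'\le k),\tag{3.6}$$
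$$2b-b^j_{k-1}-b^j_{k+1}\ge2MK^{-2}.\tag{3.7}$$

For $i\in\{1,2\}$, apply Lemma 1 to blocks of lengths $in,\ (k-i)n,\ in$. Let a prime denote translation by $in\alpha$. We get $e^X\le e^P+e^S$, where
$$X=V_k+V_k',\qquad P=V_{k+i}+V_{k-i}',\qquad S=4M+(V^{j-1}_{k-i}+V^{j+1}_{k-i})'.$$
By (3.5) and (3.6), $S\le2b-192M+\varepsilon$.

First take $i=2$. Then $P\le b_{k+1}+b+4M+\varepsilon$. Integrating $X\le\max(P,S)+\log2$ gives, for large $Q$,
$$2b\le\max(b_{k+1}+b+4M,\ 2b-192M)+M.$$
Hence $b_{k+1}\ge b-5M$.

Now take $i=1$. By (3.5) and the bound just proved, $X\ge2b-14M-\varepsilon$. By Markov's inequality, $S\le X-M$ outside a set $\Omega$ of measure at most $CK^{-4}$.

Outside $\Omega$ we have $X-P\le-\log(1-e^{-M})\le2/Q$. On $\Omega$ we use $X\le2KM$ and $P\ge-4M-\varepsilon$; the latter follows from (3.5), since all the means are nonnegative. Integrating,
$$2b-b_{k+1}-b_{k-1}\le CMK^{-3}.$$
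For large $Q$ this contradicts (3.7), and the claim is proved.

**Conclusion.** By (3.4), $\xi\le CMQ^{-c}$. So $b_k^j\le CM$ for $k\le Q^c$. By (3.5), $\int(V_k^j)^+dx\le CM$ for these $k$ and all $|y|\le r_1$. The sub-mean inequality on polydiscs gives $V_k^j\le CM$ on $|y|\le r'$. Finally, $v_N\le V_{\lfloor N/n\rfloor}+M$. ∎

**Corollary 5.** *For all $p$ and $r<h$, we have $\mathcal M(Q^p,r)=o(Q)$ along good scales. If $\alpha$ is Diophantine and $r<r''<h$, then $\mathcal M(Q^p,r)\le C\sqrt Q$ for all large $Q$, with constants that depend on $A$ only through a bound for $\|A^{\pm1}\|_{r''}$.*

*Proof.* Fix $r<r''<h$. We first check that $\mathcal M(n,r'')=o(n)$. Given $y_0$ and $\epsilon>0$, choose $n_0$ such that $a^j_{n_0}(y)<\epsilon n_0$ for $y$ near $y_0$. The Birkhoff averages of $v^j_{n_0}$ converge uniformly. By subadditivity, $v_n^j\le2\epsilon n$ for all large $n$, all $x$, and $y$ near $y_0$. Compactness gives the assertion.

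Now apply Proposition 4 a bounded number of times, starting from $n=Q$, on strips that shrink from $r''$ to $r$. In the Diophantine case, use the good scale $\lceil\sqrt Q\rceil$ instead, together with the trivial bound $\mathcal M(n,r'')\le Cn$. ∎

## 4. Separating the distinct exponents

Let $\chi_1>\dots>\chi_q$ be the distinct Lyapunov exponents.

**Proposition 6.** *There is an invariant holomorphic splitting $\mathbb C^m=\bigoplus_aE_a(z)$ over $\mathbb T^d_h$ such that, for every $y$, all exponents on $E_a$ equal $\chi_a$.*

*Proof.* Suppose $g=L_j-L_{j+1}>0$, and write $\Gamma=\Gamma^j$. Fix $r<r_1<h$ and a large good scale $Q$. Put $n=Q^2$, $R=\lceil Q^{\tau+d+1}\rceil$ and $\mu=\mathcal M(n+R,r_1)=o(Q)$. We first claim that
$$\|\Gamma_n(z)\|\ge e^{-Q}\qquad(|\operatorname{Im}z|\le r).\tag{4.1}$$

If this fails at $z_0$, then $\|\Gamma_{n+R}(z_0-l\alpha)\|\le e^{2\mu-Q}$ for $0\le l<R$. Let $f(x)$ be an entry of $\Gamma_{n+R}(z_0+x)$, and let $f_Q$ be its Fourier truncation to $|k|<Q/2$. Since $\mu=o(Q)$, both $\|f-f_Q\|_0$ and the values $f_Q(-l\alpha)$ are exponentially small in $Q$. Expanding the square and using (G2),
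$$\frac1R\sum_{l<R}|f_Q(-l\alpha)|^2\ge\big(1-CQ^{d+\tau}/R\big)\sum_k|\hat f_Q(k)|^2 .$$
So $f$ is exponentially small on all of $\mathbb T^d$. As this holds for every entry, it contradicts $a^j_{n+R}\ge0$. This proves (4.1).

Let $t_k=\|\Gamma_{kn}(z)\|$. We have $\|\wedge^2\Gamma_n\|\le e^{2\mu-gn}$. Lemma 1 for blocks of lengths $(k-1)n,\ n,\ n$ gives
$$e^{-\mu}\|\Gamma_{2n}(z+(k-1)n\alpha)\|\,t_k\le t_{k+1}+e^{2\mu-gn}t_{k-1}.$$
The proof of (4.1) applies equally with $2n$ in place of $n$. So the left side is at least $e^{-Q-\mu}t_k$. Starting from $t_1\ge e^{-Q}t_0$, induction gives $t_{k+1}\ge e^{-2Q}t_k$ for all $k$.

The singular values $s_1\ge s_2\ge\cdots$ therefore satisfy
$$\frac{s_{j+1}(A_{kn}(z))}{s_j(A_{kn}(z))}=\frac{\|\wedge^2\Gamma_{kn}(z)\|}{t_k^2}\le e^{k(2\mu+4Q-gQ^2)} .$$
Bochi and Gourmelon [BG, Theorem A] proved that a continuous invertible cocycle over a homeomorphism of a compact space has a dominated splitting of index $j$ if and only if $s_{j+1}/s_j$ decays exponentially and uniformly along the iterates. We apply this to the realification, with index $2j$. Dominated splittings of a given index are unique, so the bundles are complex.

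We thus get a continuous dominated splitting $E^+\oplus E^-$ over $|y|\le r$. Near an interior point $z_0$, the bundle $E^+$ is the uniform limit of the holomorphic families $z\mapsto A_N(z-N\alpha)E^+(z_0-N\alpha)$. So it is holomorphic. The same argument for the inverse cocycle handles $E^-$. Let $r\to h$ and intersect the splittings belonging to the different gaps. ∎

Let $P_a$ be the projections of this splitting, and put
$$\tilde A=A\sum_ae^{-\chi_a}P_a .$$
All exponents of $\tilde A$ vanish on $|y|<h$. Its determinant is a constant $e(\theta_0)$ with $\theta_0\in\mathbb R$.

For holomorphic maps, write $\bar f(z)=\overline{f(\bar z)}$ and $f^*=\bar f^{\,T}$. Each group in Theorem B is defined by some of the conditions
$$\text{(R)}\ \ \bar g=g,\qquad\text{(J)}\ \ g^*Jg=J,\qquad\det g=1,$$
where $J=\pm J^T$ is a real orthogonal matrix.

If $A$ satisfies (R), so do the $P_a$, by uniqueness. If $A$ satisfies (J), then $u^*Jw=(A_nu)^*J(A_nw)$ on the real torus. Letting $n\to\pm\infty$ shows that $E_a$ and $E_b$ are $J$-orthogonal unless $\chi_a+\chi_b=0$. Thus $\tilde A$ inherits (R) and (J) from $A$.

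## 5. Proof of Theorems A and B

The implication (3)⇒(2) follows by passing to a convergent subsequence of the matrices $D$.

The implication (2)⇒(1) holds because the exponents are conjugacy invariants and are $C^0$-continuous at a constant cocycle $D$. To see this continuity, note that each $\lambda_j$ is upper semicontinuous. It is continuous for $j=0$ and $j=m$. By an invariant cone, it is also continuous at each gap in the moduli of the eigenvalues of $D$. Concavity in $j$ gives the remaining indices.

We now prove (1)⇒(3) together with Theorem B. Assume at first that $\det A$ is constant.

### 5.1. Spectrally localized vectors

Fix $r<r_1<h$ and a large good scale $Q$. By Corollary 5 for $\tilde A$, and Cramer's rule for the negative iterates,
$$\mu:=\log Q+\max_{|n|\le Q^{\tau+2}}\log\|\tilde A_n\|_{r_1}=o(Q).$$
On holomorphic vector functions, define
$$(Tu)(z)=\tilde A(z-\alpha)u(z-\alpha),\qquad T_\theta=e(-\theta)T .$$
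Then $\|T^nu\|_{r_1}\le e^\mu\|u\|_{r_1}$ for $|n|\le Q^{\tau+2}$. Put $\ell=\lceil10m^2Q^\tau\rceil$ and $\eta=2m/\ell$, so that
$$4m\eta<Q^{-\tau}.\tag{5.1}$$

We say that $u$ *has phase* $\theta$ if
$$\|(T_\theta-1)^su\|_{r_1}\le\ell^{-s}e^{C\mu}\qquad(0\le s\le Q),$$
with $C$ independent of $Q$. If $u$ has phase $\theta$, so does $Tu$. Under (R), $\bar u$ has phase $-\theta$. Below, $c_0>0$ denotes a small constant depending only on $r_1-r$.

**Lemma 7.** *Let $u_i$ have phase $\theta_i$. Consider either*

* *$f=\det(u_1,\dots,u_m)$ and $\Theta=\theta_1+\dots+\theta_m-\theta_0$; or*
* *under (J), $f=u_1^*Ju_2$ and $\Theta=\theta_2-\theta_1$.*

*There is at most one $k\in\mathbb Z^d$ with $|k|<Q/2$ and $\|\Theta+k\cdot\alpha\|_{\mathbb T}\le\eta$. If it exists, then $\|f-\hat f(k)e_k\|_r\le e^{-c_0Q}$. Otherwise $\|f\|_r\le e^{-c_0Q}$.*

*Proof.* Uniqueness follows from (G2) and (5.1).

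Write $T_i=T_{\theta_i}$. Replacing every $u_i$ by $T_iu_i$ replaces $f$ by $\mathcal Tf:=e(-\Theta)f(\cdot-\alpha)$. We have
$$T_1\otimes\dots\otimes T_m-1=\sum_iT_1\otimes\dots\otimes T_{i-1}\otimes(T_i-1)\otimes1\otimes\dots\otimes1 .$$
So, in the determinant case, $(\mathcal T-1)^Qf$ is a sum of $m^Q$ determinants. Their columns are $T_i^{t_i}(T_i-1)^{s_i}u_i$, with $\sum s_i=Q$ and $t_i\le Q$. In the second case there are $2^Q$ similar terms. In both cases,
$$\|(\mathcal T-1)^Qf\|_{r_1}\le\eta^Qe^{C\mu}.$$
The operator $\mathcal T$ multiplies $\hat f(k)$ by $e(-\Theta-k\cdot\alpha)$, and $|e(t)-1|\ge4\|t\|_{\mathbb T}$. Hence
$$|\hat f(k)|\le4^{-Q}e^{C\mu-2\pi r_1|k|}\qquad\text{whenever }\|\Theta+k\cdot\alpha\|_{\mathbb T}>\eta .$$
For $|k|\ge Q/2$, use $|\hat f(k)|\le e^{C\mu-2\pi r_1|k|}$. Summing these bounds proves the lemma, since $\mu=o(Q)$. ∎

### 5.2. An invertible frame

Let $\Pi(w)=(2\ell+1)^{-1}\sum_{|n|\le\ell}w^n$, and let $\pi_0$ be the constant term of $\Pi^{2Q}$. This term is the sum of the squares of the coefficients of $\Pi^Q$, so $\pi_0\ge(2\ell Q+1)^{-1}$. Define
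$$U_\theta=\pi_0^{-1}\Pi(T_\theta)^{2Q}.\qquad\text{Then}\qquad\int_0^1U_\theta\,d\theta=\mathrm{Id}.$$
The coefficients of $(w-1)\Pi(w)$ have $\ell^1$ norm at most $1/\ell$. Hence, for each standard basis vector $\mathbf e_i$, the vector $U_\theta P_a\mathbf e_i$ has phase $\theta$. It is also a section of $E_a$. By multilinearity,
$$1=\sum_{a_1,\dots,a_m}\int_{[0,1]^m}\det\big(U_{\theta_1}P_{a_1}\mathbf e_1,\dots,U_{\theta_m}P_{a_m}\mathbf e_m\big)\,d\theta_1\cdots d\theta_m .$$

Average this identity over $\mathbb T^d$. We find a matrix $B_0=(u_1,\dots,u_m)$, where $u_i$ is a section of $E_{a_i}$ with phase $\theta_i$, such that
$$\Big|\int_{\mathbb T^d}\det B_0\Big|\ge m^{-m}.$$
In Lemma 7 applied to $\det B_0$, the exceptional mode must then be $k=0$. So $\det B_0$ is within $e^{-c_0Q}$ of its mean on the whole strip $r$. Consequently
$$\|B_0^{\pm1}\|_r\le e^{C\mu},\qquad\|\theta_1+\dots+\theta_m-\theta_0\|_{\mathbb T}\le\eta .\tag{5.2}$$

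Put $\theta_{-i}=-\theta_i$ for $1\le i\le m$. For $a,b\in\{\pm1,\dots,\pm m\}$, let $k_{ab}$ be the vector of $\mathbb Z^d$, if there is one, with
$$|k_{ab}|<Q/2,\qquad\|\theta_b-\theta_a+k_{ab}\cdot\alpha\|_{\mathbb T}\le2\eta .$$
It is unique by (G2) and (5.1). Moreover $k_{ba}=k_{-a,-b}=-k_{ab}$.

Consider the matrices
$$X=B_0^{-1}TB_0,\qquad W=B_0^*JB_0\ \text{ under (J)},\qquad Y=B_0^{-1}\bar B_0\ \text{ under (R)}.$$
By Cramer's rule, $X_{ij}\det B_0$ is the determinant of $B_0$ with column $i$ replaced by $Tu_j$. For $Y_{ij}$, replace that column by $\bar u_j$.

Lemma 7 and (5.2) therefore describe all entries, up to errors $e^{-c_0Q}$ in $\|\cdot\|_r$ (after decreasing $c_0$):

* $X_{ij}$ and $W_{ij}$ are multiples of $e_{k_{ij}}$;
* $Y_{ij}$ is a multiple of $e_{k_{i,-j}}$.

The multiple is zero if the index is undefined. By the decay of Fourier coefficients, such a monomial of frequency $k$ has $\|\cdot\|_r$ norm at most $e^{C\mu-c_0|k|}$.

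### 5.3. Removing the resonances

Let $\Lambda>2m$ be a large constant. From now on $C$ and $c_0$ are independent of $\Lambda$, while the threshold for $Q$ may depend on it.

There are at most $4m^2$ numbers $|k_{ab}|$. So we can choose $N=Q\Lambda^{-s}$, with $1\le s\le4m^2+1$, such that none of them lies in $(N,\Lambda N]$. Note that $\mu=o(N)$ and $\Lambda N\le Q$. Call a function *negligible* if its $\|\cdot\|_r$ norm is at most $e^{(C-c_0\Lambda)N}$.

Join $a$ and $b$ by an edge if $|k_{ab}|\le N$. The sum $k$ of the $k_{ab}$ around a simple cycle satisfies $|k|\le2mN<Q$ and $\|k\cdot\alpha\|_{\mathbb T}\le4m\eta$. By (G2) and (5.1), $k=0$. Hence there are $\kappa_a\in\mathbb Z^d$, with $|\kappa_a|\le2mN$, such that $k_{ab}=\kappa_a-\kappa_b$ on every edge.

Under (R), replace $\kappa_a$ by $(\kappa_a-\kappa_{-a})/2\in\frac12\mathbb Z^d$. The edge relations persist, and now $\kappa_{-a}=-\kappa_a$. This is the only place where the period is doubled.

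Set
$$B_1=B_0\operatorname{diag}(e_{\kappa_1},\dots,e_{\kappa_m}).$$
Then $\|B_1^{\pm1}\|_r\le e^{CN}$ and $\|B_1^{\pm1}\|_0\le e^{C\mu}$.

Replacing $B_0$ by $B_1$ multiplies $X_{ij}$ and $W_{ij}$ by $e_{\kappa_j-\kappa_i}$, up to a constant of modulus one. It multiplies $Y_{ij}$ by $e_{\kappa_{-j}-\kappa_i}$. The monomials belonging to edges become constant. All other monomials had frequency larger than $\Lambda N$, so they are negligible.

Thus $B_1^{-1}TB_1$ is constant up to a negligible error. The same holds for $B_1^*JB_1$ under (J), and for $B_1^{-1}\bar B_1$ under (R). Since $AB_1=\tilde AB_1\operatorname{diag}(e^{\chi_{a_i}})$, it also holds for $B_1(\cdot+\alpha)^{-1}AB_1$.

### 5.4. The group and the constant matrix

Let $B_2=B_1B_1(0)^{-1}$. Then $\bar B_2-B_2$ is negligible under (R), and $B_2^*JB_2-J$ is negligible under (J). Make the following negligible corrections, in order, where they apply.

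* Under (R), replace $B_2$ by $(B_2+\bar B_2)/2$.
* Under (J), put $H=J^{-1}B_2^*JB_2$ and replace $B_2$ by $B_2H^{-1/2}$, using the power series at $I$. Since $H^*J=JH$, the result satisfies (J) exactly. Condition (R) is preserved.
* For $SL(m,\mathbb R)$, the function $\det B_2$ is real on $\mathbb R^d$ and close to $e_{\kappa_1+\dots+\kappa_m}$. So $\sum\kappa_i=0$, and $\det B_2-1$ is negligible. Divide $B_2$ by $(\det B_2)^{1/m}$.

Now $B_2$ is $G$-valued on $\mathbb R^d$; for Theorem A take $G=GL(m,\mathbb C)$. We have
$$B_2(z+\alpha)^{-1}A(z)B_2(z)=D_2+F_2(z),$$
where $D_2\in G$ is the value at $z=0$ and $F_2$ is negligible. Also $\|D_2\|\le e^{C\mu}$. It remains to make the constant matrix bounded.

Suppose $D_2w=\lambda w$ with $|w|=1$, and put $\psi=B_2w$. On $\mathbb R^d$,
$$A\psi=\lambda\psi(\cdot+\alpha)+o(\|\psi\|_0).$$
Taking suprema gives $C^{-1}\le|\lambda|\le C$. Put $D_2$ in upper triangular form by a unitary matrix, and then conjugate by $\operatorname{diag}(t^{-1},\dots,t^{-m})$ with $t=1+\|D_2\|$. We obtain $S\in GL(m,\mathbb C)$ with
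$$\|S^{\pm1}\|\le e^{C\mu},\qquad\|(S^{-1}D_2S)^{\pm1}\|\le C.\tag{5.3}$$

We can take $S\in G$. The space $GL(m,\mathbb C)/U(m)$ is CAT(0), and its distance from the base point $o$ is given by $\operatorname{dist}(o,go)^2=\sum_i\log^2s_i(g)$. The group $G$ is real algebraic and stable under adjoints, so $Go$ is closed and convex. The nearest point projection onto $Go$ is $1$-Lipschitz and $G$-equivariant; see [BH, II.2.4 and II.10.58]. Let $S'o$, with $S'\in G$, be the projection of $So$. Then
$$\operatorname{dist}(o,S'o)\le\operatorname{dist}(o,So),\qquad\operatorname{dist}(S'o,D_2S'o)\le\operatorname{dist}(So,D_2So).$$
So $S'$ also satisfies (5.3), with a larger $C$.

With $B=B_2S'$ and $D=S'^{-1}D_2S'$, we have
$$\|B^{\pm1}\|_r\le e^{CN},\quad\|B^{\pm1}\|_0\le e^{C\mu},\quad\|F\|_r\le e^{(C-c_0\Lambda)N},\quad\|D^{\pm1}\|\le C.\tag{5.4}$$
Choose $\Lambda\ge C$ with $c_0\Lambda\ge(p+1)C+1$. This gives (3), with $c=\Lambda^{-4m^2-1}$.

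### 5.5. Nonconstant determinant

In general, $\det A=\text{const}\cdot e_ke^{mf}$, where $f$ is holomorphic with mean zero. Since $\lambda_m(y)$ is constant, $k=0$. The cocycle $e^{-f}A$ has constant determinant and the same exponents as $A$. Put
$$g=\sum_{0<|k|<Q}\frac{\hat f(k)}{e(k\cdot\alpha)-1}\,e_k .$$
Then $\|f+g-g(\cdot+\alpha)\|_r\le e^{-c_0Q}$.

We check that $\|g\|_r=o(Q)$. Suppose $0<|k|\le Q^{1/\tau}/4$, and apply (G1) to a point $s$ with $k\cdot s=1/2$. This gives $\|k\cdot\alpha\|_{\mathbb T}\ge1/(4Q)$. By dominated convergence, these modes contribute $o(Q)$. By (G2), the remaining modes contribute $O(Q^\tau\exp(-c_0Q^{1/\tau}))$.

In the setting of Theorem B, the functions $f$ and $g$ are real for $GL(m,\mathbb R)$, imaginary for $U(a,b)$, and zero otherwise. So $e^{-f}A$ and $e^gI$ are $G$-valued. If $B$ is the conjugacy constructed for $e^{-f}A$, then $e^gB$ satisfies (5.4) for $A$, with $e^{o(Q)}$ in place of $e^{C\mu}$. Theorems A and B are proved. ∎

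**Remark 8 (uniformity).** Suppose that $\alpha$ is Diophantine, $\det A=1$, and all exponents vanish. Then §4 and §5.5 are not needed. By Corollary 5, conclusion (3) holds for all large $Q$, with $\|B^{\pm1}\|_0\le e^{C\sqrt Q}$. All constants and thresholds depend on $A$ only through a bound for $\|A^{\pm1}\|_{r''}$, for a fixed $r''\in(r,h)$.

## 6. Proof of Theorem C

Let $\mathbf M_x$ be the $2\times2$ matrix spectral measure of $H_x$ for the cyclic pair $(\delta_0,\delta_{-1})$, and let $\mu_x=\operatorname{tr}\mathbf M_x$. Let $\nu=\frac12\int\mu_x\,dx$ be the density of states measure. Write $L$ for the top exponent at $y=0$, $\rho$ for the fibered rotation number, and $R_\theta$ for the rotation by $2\pi\theta$. We use these standard facts (see [A4, S]):

* the Thouless formula $L(z)=\int\log|z-E'|\,d\nu(E')$;
* the Combes–Thomas bound $L(E+it)\ge ct$ for $0<t<1$;
* the identity $\nu((-\infty,E])=1-2\rho(E)$;
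* conjugating by a map homotopic to $R_{k\cdot x}$ changes $\rho$ into $\rho-k\cdot\alpha$;
* $\mu_x$ is absolutely continuous on $\{E:\sup_n\|A_n^E\|_0<\infty\}$.

For small $h$, let $\Sigma_h$ be the bounded Borel set of energies whose exponents vanish on $|y|<h$. It suffices to treat each $\Sigma_h$. Fix $0<r<h$. By Theorem B and Remark 8, for all $E\in\Sigma_h$ and all large $Q$ we have an $SL(2,\mathbb R)$-conjugacy $B_Q$ from $A^E$ to $D+F$, with the uniform bounds
$$\|F\|_0\le\epsilon:=e^{-cQ},\qquad\|D\|\le C,\qquad\|B_Q\|_0\le e^{C\sqrt Q},\qquad\|B_Q\|_r\le e^Q .$$

Conjugate $D$ by a rotation to make its diagonal entries equal, and then rescale its off-diagonal entries. In this way a matrix of norm at most $\epsilon^{-1/4}$ conjugates both $D$ and $D+F$ to within $C\sqrt\epsilon$ of a normal matrix. That matrix is within $C\sqrt\epsilon$ of a rotation, since otherwise an invariant cone would give $L(E)>0$. Hence
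$$\text{spectral radius of }D\le1+C\sqrt\epsilon,\qquad\|\rho(D+F)-\rho(D)\|_{\mathbb T}\le C\sqrt\epsilon.\tag{6.1}$$

**Step 1: an upper bound for $\mu_x$.** We show that, uniformly in $x$ and $E\in\Sigma_h$,
$$\mu_x([E-t,E+t])\le Ct^{1/12}.\tag{6.2}$$

Given a large integer $\ell$, take the least $Q$ with $\epsilon\le\ell^{-4}$. Then $\|B_Q\|_0=\ell^{o(1)}$. For $1\le n\le\ell$, (6.1) gives $\|D^n\|\le Cn$ and $|\operatorname{tr}D^n|\le3$. Expanding the product gives $\|(D+F)_n-D^n\|_0\le C\ell^3\epsilon$.

By Cayley–Hamilton, $\max(|D^nw|,|D^{2n}w|)\ge|w|/4$. It follows that
$$\max_{0\le n\le\ell}\|A^E_n\|_0\le\ell^{1+o(1)},\qquad\sum_{n=0}^\ell|A_n^E(x)w|^2\ge\ell^{1-o(1)}|w|^2 .\tag{6.3}$$

Let $p_n(E')$ be the first row of $A_n^{E'}(x)$. Then $\delta_n=p_{n,1}(H_x)\delta_0+p_{n,2}(H_x)\delta_{-1}$, so the rows $p_n$ are orthonormal with respect to $\mathbf M_x$. Put
$$\mathcal K(E')=\sum_{n=-1}^\ell p_n(E)^Tp_n(E'),\qquad Z(E')=\mathcal K(E)^{-1}\mathcal K(E').$$
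Orthonormality gives $\int Z\,d\mathbf M_x\,Z^T=\mathcal K(E)^{-1}$. By (6.3), this matrix has norm at most $\ell^{-1+o(1)}$.

For $|E'-E|\le\ell^{-6}$ and $n\le\ell$, (6.3) also gives $\|A_n^{E'}-A_n^E\|_0\le\ell^{-3+o(1)}$. So $\|Z(E')-I\|\le1/2$ on this interval. Taking traces, the interval has $\mu_x$-measure at most $\ell^{-1/2}$. This proves (6.2).

**Step 2: a lower bound for $\nu$.** For $E\in\Sigma_h$ and small $t$,
$$ct^3\le L(E+it^3)-L(E)=\frac12\int\log\Big(1+\frac{t^6}{|E-E'|^2}\Big)d\nu(E').$$
The region $|E-E'|\ge t$ contributes at most $t^4$. Averaging (6.2) over $x$ shows that the region $|E-E'|\le t^{100}$ contributes $O(t^4)$. On the remaining region the integrand is $O(\log(1/t))$. Hence, uniformly for small $t$,
$$\nu((E-t,E+t))\ge t^4.\tag{6.4}$$

**Step 3: resonant energies have measure zero.** For $k\in\frac12\mathbb Z^d$, consider the set
$$\{E\in\Sigma_h:\|2\rho(E)-k\cdot\alpha\|_{\mathbb T}<t^4/3\}.$$
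On this set, the values of $2\rho$ lie in at most two intervals of length less than $t^4$. By (6.4), neither interval can contain the values at three $t$-separated points of $\Sigma_h$. So the set is covered by four intervals of radius $t$ centered in $\Sigma_h$. By (6.2), its $\mu_x$-measure is at most $Ct^{1/12}$.

Letting $t\to0$ disposes of exact resonances. The Borel–Cantelli lemma then shows that $\mu_x$-almost every $E\in\Sigma_h$ satisfies
$$\inf_{k\in\frac12\mathbb Z^d}e^{\gamma|k|}\,\|2\rho(E)-k\cdot\alpha\|_{\mathbb T}>0\qquad\text{for every }\gamma>0.\tag{6.5}$$

**Step 4: condition (6.5) implies bounded iterates.** Fix such an $E$ and write $\rho=\rho(E)$.

The map $B_Q$ is homotopic to $R_{k\cdot x}$ for some $k\in\frac12\mathbb Z^d$, and $|k|\le CQ$. Indeed, $(B_Q)_{11}+i(B_Q)_{21}$ has modulus at least $e^{-C\sqrt Q}$ on $\mathbb R^d$. So it has the same winding numbers as its Fourier truncation of degree $CQ$.

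By (6.1), $\rho(D)=\rho-k\cdot\alpha+O(\sqrt\epsilon)$. By (6.5), $\|2\rho(D)\|_{\mathbb T}\ge e^{-o(Q)}$. Thus $D=SR_{\rho(D)}S^{-1}$, with $S\in SL(2,\mathbb R)$ and $\|S\|\le e^{o(Q)}$. The map $\tilde B_Q=B_QSR_{-k\cdot x}$ satisfies
$$\|\tilde B_Q(\cdot+\alpha)^{-1}A^E\tilde B_Q-R_\rho\|_0\le e^{-cQ/3},\qquad\|\tilde B_Q\|_0\le e^{o(Q)},\qquad\|\tilde B_Q\|_r\le e^{CQ}.\tag{6.6}$$

Let $Y=\tilde B_Q^{-1}\tilde B_{Q+1}$. On $\mathbb R^d$,
$$Y(x+\alpha)=R_\rho Y(x)R_{-\rho}+O(e^{-cQ/4}).$$
Write $Y(x)$ as the map $w\mapsto a(x)w+b(x)\bar w$ of $\mathbb C=\mathbb R^2$. Then
$$b(x+\alpha)=e(2\rho)b(x)+O(e^{-cQ/4}).$$
By (6.5), for any fixed $C'$, the Fourier coefficients of $b$ of order at most $C'Q$ are bounded by $e^{-cQ/4+o(Q)}$. Since $\|b\|_r\le e^{CQ}$, the other coefficients sum to at most $e^{-Q}$ if $C'$ is large. So $\|b\|_0\le e^{-cQ/5}$.

As $|a|^2-|b|^2=1$, we get $\|Y\|_0\le1+2e^{-cQ/5}$. Therefore $\sup_Q\|\tilde B_Q\|_0<\infty$. For each fixed $n$, letting $Q\to\infty$ in (6.6) gives
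$$\|A_n^E\|_0\le\sup_Q\|\tilde B_Q\|_0^2 .$$

So the iterates are bounded for $\mu_x$-almost every $E\in\Sigma_h$, and $\mu_x$ is absolutely continuous on $\Sigma_h$. ∎
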